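\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\X{\mathfrak{X}}
\def\U{\mathfrak{U}}
\def\h{\mathfrak{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GK}{GKdim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title{Fractional growth for simple Noetherian domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, over every field of characteristic zero, a finitely presented simple Noetherian domain of Gelfand--Kirillov dimension $41/2$. We also construct one whose growth is $n^{13}\log n$. In both cases the growth is governed by the height, over a function field, of products taken along the orbits of a skew shift on a power of the Legendre curve.
\end{abstract}

\maketitle

\section{Introduction}
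Let $R$ be a finitely generated algebra over a field $k$, and let $V\ni 1$ be a finite dimensional subspace which generates it. Write $V^n$ for the span of the products of $n$ elements of $V$. The {\em Gelfand--Kirillov dimension} of $R$ is
$$\GK R:=\limsup_{n}\frac{\log \dim_k V^n}{\log n}.$$
We say that $R$ has {\em growth} $n^a(\log n)^b$ if $\dim_k V^n\asymp n^a(\log n)^b$. Neither notion depends on $V$.

It is a long-standing problem whether this dimension, when finite, must be an integer if $R$ is Noetherian, or if $R$ is a domain. We show that the answer is negative even for simple algebras which have both properties.

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero. There exist two $k$-algebras $R_2$ and $R_3$ which are finitely presented, simple, left and right Noetherian domains, with center $k$ and finite global dimension, such that:
\begin{enumerate}
\item $R_3$ has growth $n^{41/2}$, so that $\GK R_3=41/2$;
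\item $R_2$ has growth $n^{13}\log n$.
\end{enumerate}
\end{thm}

\begin{rem}\normalfont
Both algebras are defined over $\mathbb{Q}$. Since their center is $k$, the fractional exponent cannot be removed by inverting central elements and measuring growth over a larger field. Point (2) shows that a simple Noetherian domain of integer dimension $d$ can have infinite multiplicity, in the sense that $n^{-d}\dim V^n\to\infty$.
\end{rem}

Here is the idea of the construction. Let $E$ be the Legendre curve over $k(t)$. We take a unipotent automorphism $\tau$ of $E^m$ and a function $h$ on $E^m$ whose zeros and poles have canonical height zero. The algebra $R_m$ is generated by differential operators and by the birational map $(a,y)\mapsto(\tau(a),h(a)y)$. Its growth is an integer power of $n$ times the height of $h\cdot (h\circ\tau)\cdots (h\circ\tau^{n-1})$. This height is computed at the places of bad reduction, where it is the $L^1$ norm of a Birkhoff sum on a real torus. It has order $\log n$ when $m=2$ and $\sqrt n$ when $m=3$.

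Other values and a graded example follow from the theorem.

\begin{cor}\label{cor}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item Every $d\in\frac12+\Z$ with $d\geq 65/2$ is the Gelfand--Kirillov dimension of a finitely presented simple Noetherian domain over $k$.
\item There is a connected graded domain over $k$, finitely generated in degree one, of Gelfand--Kirillov dimension $43/2$.
\end{enumerate}
\end{cor}

The graded domain in (2) is not claimed to be Noetherian, and we leave open the integrality problem for connected graded Noetherian algebras.

Let us recall what was known; see \cite{KL} and \cite[Chapter 8]{MR} for general accounts. W. Borho and H. Kraft \cite{BK} showed that every real number $d\geq 2$ is the dimension of a finitely generated algebra. Simple algebras of non-integer dimension can be obtained from \'etale groupoids, as in the work of V. Nekrashevych \cite{Ne}. These examples have zero divisors and are not Noetherian. Borho and Kraft also observed that inverting infinitely many translates of a function can increase the growth of the Weyl algebra. Our algebras involve a localization of this kind.

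In the other direction, integrality holds for enveloping algebras of finite dimensional Lie algebras and for group algebras of finitely generated nilpotent groups (see \cite{KL}). It was proved for connected graded Noetherian algebras of finite global dimension by D. Stephenson and J. Zhang \cite{SZ}, for twisted homogeneous coordinate rings of $\sigma$-ample line bundles by D. Keeler \cite{Ke}, and for birationally commutative surfaces by D. Rogalski \cite{Ro}. A. Smoktunowicz \cite{Sm} proved the conjecture of M. Artin and J. T. Stafford \cite{AS} that no connected graded domain has dimension strictly between $2$ and $3$.

Throughout, implied constants and constants denoted by $C$ do not depend on $n\geq2$.

\section{A height function}\label{sec:height}

In this section and the next, $k$ is algebraically closed of characteristic zero and $m\in\{2,3\}$. Set $K=k(t)$, $S=\{0,1,\infty\}$ and $\Lambda=\mathbb{P}^1_k\setminus S$. Let $E$ be the elliptic curve
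$$w^2=x(x-1)(x-t)$$
over $K$. Then $X=E^m$ is the generic fiber of an abelian scheme $\X\to\Lambda$. We write $a=(a_1,\dots,a_m)$ for a point of $X$, we put $x_i=x(a_i)$ and $w_i=w(a_i)$, and we let $F=K(X)$. A nonzero linear form $\ell$ with integer coefficients defines a morphism $X\to E$, hence a divisor $\ell^*(O)$.

For each $v\in\mathbb{P}^1(k)$ we extend the absolute value $e^{-\ord_v}$ from $K$ to $F$. If $v\in\Lambda$, we use the order of vanishing along the fiber $\X_v$ and denote the result by $|\cdot|_v$.

If $v\in S$, the $j$-invariant of $E$ has a pole at $v$. We fix a finite extension $k((\pi))$ of $K_v$ and an isomorphism of $E$ over it with a Tate curve $\mathbb{G}_m/q^{\Z}$, see \cite[Chapter V]{Si}. Every $g\in F$ is then a quotient of two Laurent series in $u=(u_1,\dots,u_m)$ which converge on the whole torus. For $\xi\in\R^m$, the Gauss norm
$$\Big|\sum c_\alpha u^\alpha\Big|_{v,\xi}:=\max_\alpha |c_\alpha|\,|q|^{\alpha\cdot\xi}$$
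induces an absolute value on $F$. For $g\neq0$, the function $\xi\mapsto\log|g|_{v,\xi}$ is continuous, piecewise affine and $\Z^m$-periodic. For $M\in\mathrm{GL}_m(\Z)$ we have
\begin{equation}\label{equiv}
|g\circ M|_{v,\xi}=|g|_{v,M\xi}.
\end{equation}
We integrate over this family of absolute values by setting
$$\int\log|g|:=\sum_{v\in\Lambda(k)}\log|g|_v+\sum_{v\in S}\int_{\R^m/\Z^m}\log|g|_{v,\xi}\,d\xi ,$$
and similarly for other integrands. The {\em height} of an element $f\in F$, and that of a nonzero finite dimensional $k$-subspace $U\subset F$, are
$$\h(f):=\int\log^+|f|,\qquad \h(U):=\int\log\max_{g\in U}|g| .$$
The maximum is attained on any basis of $U$, because the absolute values are trivial on $k$.

The first proposition is what allows us to adjoin differential operators without losing control of the growth.

\begin{prop}\label{der}
Let $\partial$ be a $k$-derivation of $F$. There is $C>0$ such that $|\partial g|_{v,\xi}\leq C|g|_{v,\xi}$ for all $g\in F$, $v\in S$ and $\xi\in\R^m$.
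\end{prop}
\begin{proof}
Let $\delta_0=\pi\,d/d\pi$ act on the coefficients of Laurent series, and let $\delta_i=u_i\,\partial/\partial u_i$ for $1\le i\le m$. These derivations do not increase Gauss norms, and the same then holds on the field of fractions. We have $\delta_0t\neq0$ and $\delta_ix_i\neq0$, while $\delta_it=\delta_ix_j=0$ for $i\geq1$ and $j\neq i$. A $k$-derivation of $F$ is determined by its values on $t,x_1,\dots,x_m$. Hence $\partial=\sum c_i\delta_i$ on $F$ for some meromorphic functions $c_i$. The norms $|c_i|_{v,\xi}$ are bounded for $\xi\in[0,1]^m$, and we conclude by periodicity.
\end{proof}

The next inequality is a case of the Mahler formula \cite{CT} for canonical heights, with the canonical measures described in \cite{Gu}. We give a direct proof.

\begin{prop}\label{mahler}
Let $\Delta=\sum_i\ell_i^*(O)$ be a finite sum and let $g\in F^*$ satisfy $\mathrm{div}(g)+\Delta\geq0$ on $X$. Then $\int\log|g|\geq0$.
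\end{prop}
\begin{proof}
For a prime $p$, let $T_p$ be the set of $p$-torsion points of $X(\overline K)$ which lie neither on $\Delta$ nor on $\mathrm{div}(g)$. It is stable under the Galois group. By induction on $m$, a fixed proper closed subset of $E^m$ contains $O(p^{2m-2})$ points of $p$-torsion. Thus $T_p$ contains all but a proportion $O(p^{-2})$ of these points. Let $a\in T_p$.

If $v\in\Lambda$, the reduction of $a$ at a place above $v$ lies on no divisor $\ell_i^*(O)$, because $\X[p]$ is finite \'etale over $\Lambda$. So $(t-v)^{-\ord_v g}g$ is regular there, and $|g(a)|\leq|g|_v$.

If $v\in S$, we represent $a$ by $u=(\zeta_iq^{\xi_i})_i$ with $\zeta_i^p=1$ and $\xi\in\frac1p\Z^m$. Let
$$\theta(s)=\prod_{n\geq0}(1-q^ns)\prod_{n\geq1}(1-q^n/s).$$
The function $G=g\prod_i\theta(u^{\ell_i})$ is analytic on the torus, so $|G(a)|\leq|G|_{v,\xi}$. If a number $q^nu^{\pm\ell_i}$ has absolute value $1$, then it is a $p$-th root of unity, different from $1$ because $\ell_i(a)\neq O$. The residue characteristic is zero, so in all cases
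$$|1-q^nu^{\pm\ell_i}|=\max(1,|q^nu^{\pm\ell_i}|).$$
Thus the absolute value of $\theta(u^{\ell_i})$ at $a$ equals its Gauss norm, and $|g(a)|\leq|g|_{v,\xi}$.

Apply the product formula to $\prod_{a\in T_p}g(a)\in K^*$ and divide by $p^{2m}$. Each class $\xi\in\frac1p\Z^m/\Z^m$ comes from exactly $p^m$ points of $X[p]$. The Riemann sums therefore converge to the integrals as $p\to\infty$, which gives the result.
\end{proof}

We deduce two relations between heights and dimensions over $k$.

\begin{prop}\label{dim}
Let $\Delta=\sum_i\ell_i^*(O)$, and let $U\subset H^0(X,\Delta)\subset F$ be a nonzero finite dimensional $k$-subspace.
\begin{enumerate}
\item If the quadratic form $Q=\sum_i\ell_i^2$ is positive definite, then
$$\dim_kU\leq(\h(U)+1)\det Q .$$
\item If $f\in F$ and $\h(f)>\h(U)$, then the sum $\sum_{j\geq0}Uf^j$ is direct.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Fix $v\in\Lambda(k)$ and let $\nu$ be the minimum of $\ord_v$ on $U$. For $g\in U\setminus\{0\}$, Proposition \ref{mahler} gives
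$$0\leq\int\log|g|\leq\h(U)-(\ord_vg-\nu).$$
So the filtration of $U$ by $\ord_v$ has at most $\h(U)+1$ nonzero graded pieces. Each of them embeds in $H^0(\X_v,\Delta_v)$. The divisor $\Delta_v$ is ample, and the intersection number of $m$ divisors $\ell_i^*(O)$ is the square of the determinant of the corresponding forms. By Riemann--Roch and the Cauchy--Binet formula, $h^0(\X_v,\Delta_v)=\Delta_v^m/m!=\det Q$.

(2) Suppose that $\sum_{j=0}^rg_jf^j=0$ with $g_j\in U$ and $g_r\neq0$. The ultrametric inequality gives $|g_r|\max(1,|f|)\leq\max_j|g_j|$ for each absolute value. Integrating, and applying Proposition \ref{mahler} to $g_r$, we get $\h(f)\leq\h(U)$.
\end{proof}

\section{Preliminaries for the skew shift}\label{sec:shift}

Consider the automorphism
$$\tau(a_1,\dots,a_m)=(a_1,\;a_2+a_1,\;\dots,\;a_m+a_{m-1})$$
of $\X$, and let $\sigma(g)=g\circ\tau$ for $g\in F$. From now on $\ell_j$ denotes the last coordinate of $\tau^j$, for $j\in\Z$:
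$$\ell_j(a)=a_2+ja_1\quad(m=2),\qquad \ell_j(a)=a_3+ja_2+\tbinom j2a_1\quad(m=3).$$
Set $h=x_m^2/t$, and define $h_j\in F^*$ for $j\in\Z$ by $h_0=1$ and $h_{j+1}=h_j\,\sigma^j(h)$.

Let $T=(0,0)\in E$. The divisor of $\sigma^j(h)$ on $\X$ is $4\ell_j^*(T)-4\ell_j^*(O)$. The divisors $\ell_j^*(T)$ and $\ell_j^*(O)$, for $j\in\Z$, are prime, horizontal and pairwise distinct. Consequently $h_j\neq1$ for $j\neq0$, we have $|h_j|_v=1$ for $v\in\Lambda$, and
\begin{equation}\label{four}
|\ord_Zh_j|\leq4\quad\text{for every prime divisor $Z$ of $\X$.}
\end{equation}

We set $\rho(n)=\log n$ if $m=2$, and $\rho(n)=\sqrt n$ if $m=3$.

\begin{prop}\label{birkhoff}
We have $\h(h_n)\gg\rho(n)$ and $\int\max_{|j|\leq n}\big|\log|h_j|\big|\ll\rho(n)$.
\end{prop}
\begin{proof}
Only the places $v\in S$ contribute. For such a place, write $\log|h|_{v,\xi}=\varphi(\xi_m)$. The function $\varphi$ is continuous and piecewise affine on $\R/\Z$, so its Fourier coefficients satisfy $\sum_r|\hat\varphi(r)|<\infty$.

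Translation by $T$ sends $x$ to $t/x$, hence $h$ to $1/h$, and it acts on $\R/\Z$ by a rotation. Therefore $\hat\varphi(0)=0$.

Moreover $\varphi\neq0$ when $v=0$. Indeed, the Legendre and Tate equations are both minimal at this place. So $x$ differs from the first coordinate of the Tate curve by an invertible integral affine transformation. That coordinate reduces to $u/(1-u)^2$, whence $|x_m|_{0,0}=1$ and $\varphi(0)=1$.

By \eqref{equiv}, for $n\geq1$,
$$S_n(\xi):=\log|h_n|_{v,\xi}=\sum_{r\neq0}\hat\varphi(r)W_n(r\xi),\qquad W_n(\xi):=\sum_{j=0}^{n-1}e^{2\pi i\ell_j(\xi)}.$$
Since $S_n$ has mean zero, the place $v$ contributes $\frac12\|S_n\|_1$ to $\h(h_n)$. The map $\tau$ preserves the Haar measure of $\R^m/\Z^m$, and $\sigma^n(h_{-j})=h_{n-j}/h_n$. It therefore suffices to prove that $\|\max_{1\leq j\leq n}|S_j|\|_1\ll\rho(n)$, and that $\|S_n\|_1\gg\rho(n)$ when $\varphi\neq0$.

Suppose $m=2$. For $j\leq n$ we have $|W_j(r\xi)|\leq\min(n,\mathrm{dist}(r\xi_1,\Z)^{-1})$. The integral of the right hand side is $O(\log n)$ and does not depend on $r\ne0$. This gives the upper bound. For the lower bound, choose $r$ with $\hat\varphi(r)\neq0$ and take the $r$-th Fourier coefficient in $\xi_2$:
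$$\|S_n\|_1\geq|\hat\varphi(r)|\int_0^1\Big|\sum_{j=0}^{n-1}e^{2\pi irj\xi_1}\Big|\,d\xi_1\gg\log n .$$

Suppose $m=3$. The equality $\ell_{j_1}+\ell_{j_2}=\ell_{j_3}+\ell_{j_4}$ forces $\{j_1,j_2\}=\{j_3,j_4\}$. Hence $\|W_n\|_4^4\leq2n^2$ and $\|S_n\|_4\ll\sqrt n$. The forms $r\ell_j$ with $r\neq0$ are pairwise distinct, so $\|S_n\|_2^2=n\|\varphi\|_2^2$. H\"older's inequality
$$\|S_n\|_2^2\leq\|S_n\|_1^{2/3}\|S_n\|_4^{4/3}$$
gives the lower bound. For the upper bound we use the classical dyadic argument (see \cite{Se}). For $j\leq2^s$, the sum $S_j$ splits into dyadic blocks, at most one of each length. There are $2^{s-i}$ blocks of length $2^i$, and each has $L^4$ norm $O(2^{i/2})$. Thus
$$\Big\|\max_{j\leq2^s}|S_j|\Big\|_4\ll\sum_{i=0}^s2^{(s-i)/4}\,2^{i/2}\ll2^{s/2}.\qedhere$$
\end{proof}

Let $\mathcal P_n\subset F$ be the set of monomials of degree at most $n$ in the functions $\sigma^j(x_i)$ and $\sigma^j(w_i)$, for $0\leq j\leq n$ and $1\leq i\leq m$. The first step of the next proof is an elementary form of a lower bound for Hilbert functions due to M. Chardin and P. Philippon \cite{CP}.

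\begin{prop}\label{rank}
The span of $\mathcal P_n$ over $K$ has dimension $\gg n^{m^2+m}$.
\end{prop}
\begin{proof}
We work over $\overline K$. For $1\leq i\leq m$, let
$$I_i=\{10in+1,\dots,10in+n\},\qquad f_i=\sum_{j\in I_i}\sigma^j(x_m).$$
We will see in the second step that $f=(f_1,\dots,f_m):X\dashrightarrow\mathbb{A}^m$ is generically finite, of degree $\delta\gg n^{m^2}$.

{\em Step 1: the span of $\mathcal P_{Cn}$ has dimension at least $\delta\binom{n+m}{m}$.}
The $N=2m(31n+1)$ functions $\sigma^j(x_i),\sigma^j(w_i)$ with $0\leq j\leq31n$ map $X$ birationally onto a subvariety $Y\subset\mathbb{A}^N$. Each coordinate of index $j+1$ is a fixed rational function of the coordinates of index $j$. Clear the denominators in these relations and add the $m$ Weierstrass equations of index $0$. This gives $N-m$ polynomials of bounded degree which vanish on $Y$ and have independent differentials at its generic point.

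Let $c\in\overline K^m$ be general. Adding the linear polynomials $f_i-c_i$, we obtain polynomials $G_1,\dots,G_N$ for which each of the $\delta$ points of $f^{-1}(c)$ is a nondegenerate common zero. For such a point $p$, write $G_r=\sum_sG_{rs}\cdot(Z_s-p_s)$ with $G_{rs}$ of bounded degree. The polynomial $\det(G_{rs})$ has degree $O(n)$. It is nonzero at $p$ and vanishes at every other common zero. Hence there are monomials $g_1,\dots,g_\delta$ of degree $O(n)$ whose matrix of values on $f^{-1}(c)$ is invertible.

The $g_r$ are linearly independent over $\overline K[f_1,\dots,f_m]$. Indeed, $f-c$ is a system of local coordinates at each point of $f^{-1}(c)$, so the terms of lowest degree in $f-c$ of a relation would contradict this invertibility. The functions $g_rf^\alpha$ with $|\alpha|\leq n$ are therefore independent, as required.

{\em Step 2: $\delta\gg n^{m^2}$.}
Call $a\in X(\overline K)$ {\em good} if, for each $i$, there is exactly one $j_i\in I_i$ with $\ell_{j_i}(a)=O$. Near such a point $1/f_i$ is regular, with zero set $\{\ell_{j_i}=O\}$. The forms $\ell_{j_1},\dots,\ell_{j_m}$ are linearly independent. So a good point is an isolated point of the fiber of $(1/f_1,\dots,1/f_m)$ over the origin. If there is a good point, then $f$ is generically finite, and $\delta$ is at least the number of good points because $\mathbb{A}^m$ is normal. To count these points, recall that $E$ has at least $d^2/2$ points of exact order $d$.

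If $m=2$, choose $j_1\in I_1$, $j_2\in I_2$ and a point $b$ of exact order $j_2-j_1>9n$. The point $a$ with $\ell_j(a)=(j-j_1)b$ for all $j$ is good. This gives $\gg n^4$ good points.

If $m=3$, choose $j_i\in I_i$ such that $d_1=j_2-j_1$ and $d_2=j_3-j_2$ are coprime. For a fixed $j_2$, the number of excluded pairs $(j_1,j_3)$ is at most
$$\sum_{p\leq11n}(n/p+1)^2\leq0.46\,n^2+O(n\log n),$$
where $p$ runs over the primes. So there are $\gg n^3$ choices. With $d_3=j_3-j_1$, the integers $d_1,d_2,d_3$ are pairwise coprime and larger than $9n$. Let $Q_i(j)=\prod_{i'\neq i}(j-j_{i'})$, and choose $b_i\in E$ of exact order $d_i$. There is a unique point $a$ such that
$$\ell_j(a)=Q_1(j)b_1+Q_2(j)b_2+Q_3(j)b_3\quad\text{for all }j\in\Z .$$
Since $d_i$ divides $Q_i(j_i)$, we have $\ell_{j_i}(a)=O$ for each $i$.

Conversely, assume $\ell_j(a)=O$. By coprimality, $d_i$ divides $Q_i(j)$ for each $i$. We also have
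$$Q_1\equiv Q_2\ (\mathrm{mod}\ d_1),\qquad Q_2\equiv Q_3\ (\mathrm{mod}\ d_2),\qquad Q_3\equiv Q_1\ (\mathrm{mod}\ d_3).$$
So each $Q_i(j)$ is divisible by the product of two of $d_1,d_2,d_3$, which exceeds $81n^2$. But if $j\in I_i\setminus\{j_i\}$ and $i'\neq i$, then $0<|Q_{i'}(j)|<21n^2$. Hence $a$ is good.

The point $a$ determines $(j_1,j_2,j_3)$. Since $a_1=2(b_1+b_2+b_3)$, it comes from at most four triples $(b_1,b_2,b_3)$. We obtain $\gg n^3\cdot n^6$ good points.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
The objects $\X$, $F$, $\sigma$ and $h$ are defined over any field $k$ of characteristic zero. Let $\U\subset\X$ be the open set where $2a_i\neq O$ for all $i$. It is affine, with coordinate ring generated by $t^{\pm1}$, $(t-1)^{-1}$, the $x_i$ and the $w_i^{\pm1}$. The function $h$ is a unit on $\U$. Extend $\sigma$ to $F(y)$ by
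$$\sigma(y)=hy,\qquad\text{so that}\qquad\sigma^j(y)=h_jy .$$
For $r\leq s$, let $A_{r,s}$ be the ring generated by the $\sigma^j(\mathcal O(\U)[y^{\pm1}])$ with $r\leq j\leq s$. For any $j_0\in[r,s]$ we have
$$A_{r,s}=\mathcal O\Big(\bigcap_{j=r}^s\tau^{-j}\U\Big)\big[\sigma^{j_0}(y)^{\pm1}\big].$$
Thus enlarging the interval $[r,s]$ corresponds to an open immersion of smooth affine varieties. Let $A$ be the union of all the $A_{r,s}$. Then $\sigma(A)=A$.

The functions $\mathbf x=(t,x_1,\dots,x_m,y)$ are \'etale coordinates on $\mathrm{Spec}\,A_{0,0}$. The corresponding $m+2$ partial derivatives commute and form a basis of the module of $k$-derivations of $A$. Let $D=\bigoplus_\alpha A\partial^\alpha$ be the ring generated by $A$ and its derivations. The automorphism $\sigma$ extends to $D$, and we define
$$R=R_m:=D[z^{\pm1};\sigma]=\bigoplus_{\alpha\in\mathbb{N}^{m+2},\ j\in\Z}A\,\partial^\alpha z^j,\qquad zPz^{-1}=\sigma(P).$$

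\medskip
{\em $R$ is a Noetherian domain of finite global dimension.}
For $r\le0\le s$, every ideal of $A_{r,s}$ is generated by its intersection with $A_{0,0}$. The same then holds for $A$. So $A$ is a Noetherian domain, and its local rings are regular of dimension at most $m+2$. The ring $R$ is obtained from $A$ by $m+2$ Ore extensions and one skew Laurent extension. These operations preserve the required properties \cite[Chapters 1 and 7]{MR}.

\medskip
{\em $R$ is simple with center $k$.}
For $P\in D$ we have $[Pz^j,y]=(Ph_jy-yP)z^j$. If $j\neq0$, this operation multiplies the principal symbol of $P$ by $(h_j-1)y\neq0$, so it is injective. If $j=0$, it is locally nilpotent.

Let $I\neq0$ be an ideal, and take a nonzero element $\sum P_jz^j\in I$ with as few terms as possible. We may assume $P_0\neq0$. Repeated commutators with $y$ remove $P_0$ and no other term, so this element is $P_0$. Taking commutators with the coordinates, we get $I\cap A\neq0$, and hence $I\cap A_{0,0}\neq0$. This last ideal is stable under all partial derivatives. By Taylor's formula it has no zero on $\mathrm{Spec}\,A_{0,0}$, and $I=R$.

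Similarly, a central element commutes with $y$, so it lies in $D$. It commutes with $\mathbf x$, so it lies in $A$. Its partial derivatives vanish, so it lies in $k$.

\medskip
{\em $R$ is finitely presented.}
If $B\to B'$ corresponds to an open immersion of affine schemes, then $B'\otimes_BB'=B'$. It follows that a derivation from $B'$ to a $B'$-bimodule which vanishes on $B$ is zero.

For $r\leq0\leq s$, the algebra $D_{r,s}=\bigoplus A_{r,s}\partial^\alpha$ is finitely presented, and $\sigma(D_{-1,0})=D_{0,1}$. Let $R'$ be the finitely presented algebra generated by $D_{-1,1}$ and $z^{\pm1}$ subject to $zPz^{-1}=\sigma(P)$ for $P\in D_{-1,0}$.

Suppose that the map $A_{-1,1}\to R'$ has been extended to $\iota:A_{-1,s}\to R'$, compatibly with $\sigma$. Conjugation by $z$ gives $\iota':A_{0,s+1}\to R'$, which agrees with $\iota$ on $A_{0,s}$. For $b\in A_{-1,s}$, the derivation $[\iota(b),\iota'(\cdot)]$ vanishes on $A_{0,s}$, so it is zero. Hence $\iota$ extends to
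$$A_{-1,s}\otimes_{A_{0,s}}A_{0,s+1}=A_{-1,s+1}.$$
By induction and conjugation we obtain $\iota:A\to R'$, compatible with $\sigma$. For each partial derivative $\partial$, the derivation $b\mapsto[\partial,\iota(b)]-\iota(\partial b)$ vanishes on $A_{0,0}$, hence on $A$. So $R'$ is spanned by the sets $\iota(A)\partial^\alpha z^j$, and $R'\to R$ is an isomorphism.

\medskip
{\em Reduction to the growth of $A$.}
Growth does not change under extension of scalars, so we now assume that $k$ is algebraically closed. Let $V$ be the span of $1$ and of the following {\em letters}: the functions $t^{\pm1},(t-1)^{-1},x_i,w_i^{\pm1},y^{\pm1}$, the partial derivatives, and $z^{\pm1}$. The algebra $R$ acts on $A$, with $z$ acting as $\sigma$. Set $M_n=V^n\cdot1\subset A$.

For $b\in A$ we have $\partial(b)=[\partial,b]$ and $\sigma^{\pm1}(b)=z^{\pm1}bz^{\mp1}$ in $R$. By induction, $M_n\subset V^{2n}$. Conversely, a word of length at most $n$ has the form $Pz^j$ with $|j|\leq n$ and $P=\sum_{|\alpha|\leq n}c_\alpha\partial^\alpha\in V^{2n}$. The formula
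$$\alpha!\,c_\alpha=\sum_{\beta\leq\alpha}\binom\alpha\beta(-\mathbf x)^{\alpha-\beta}P(\mathbf x^\beta)$$
shows that $c_\alpha\in M_{3n}$. We conclude that
\begin{equation}\label{reduce}
\dim V^{4n}\gg n^{m+3}\dim M_n,\qquad\dim V^n\ll n^{m+3}\dim M_{3n}.
\end{equation}
We claim that
\begin{equation}\label{claim}
\dim M_n\asymp n^{m^2+m+2}\rho(n).
\end{equation}
By \eqref{reduce}, the claim gives $\dim V^n\asymp n^{m^2+2m+5}\rho(n)$. This is $n^{41/2}$ for $m=3$ and $n^{13}\log n$ for $m=2$, as stated in the theorem.

\medskip
{\em The upper bound in \eqref{claim}.}
A word of length at most $n$ sends $1$ to an element $gy^e$ with $|e|\leq n$ and $g$ regular on $\bigcap_{|j|\leq n}\tau^{j}\U$. Let $U_n$ be the $k$-span of these functions $g$. Then $\dim M_n\leq(2n+1)\dim U_n$.

Let $|\cdot|$ be either one of the absolute values $|\cdot|_{v,\xi}$ with $v\in S$, or $e^{-\ord_Z}$ for a prime divisor $Z$ of $\X$. Both families are stable under $\sigma^{\pm1}$. The letters other than $y^{\pm1}$, $\partial/\partial y$ and $z^{\pm1}$ preserve $F$, and they increase $\log|\cdot|$ by at most a constant $C$ independent of the absolute value. For the first family this follows from Proposition \ref{der}. For the second it holds because these letters are fixed rational functions and rational vector fields on the smooth variety $\X$.

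For $j\in\Z$, $g\in F$ and $e\in\Z$, put
$$N_j(gy^e)=\log|\sigma^j(g)|+e\log|h_j| .$$
Then $N_j\circ\sigma^{\pm1}=N_{j\pm1}$, and every letter other than $z^{\pm1}$ increases $N_j$ by at most $C+\big|\log|h_j|\big|$. Start with $N_0$ and remove the letters of the word one at a time from the left. Since $N_j(1)=0$, we find
\begin{equation}\label{word}
\log|g|\leq n\Big(C+\max_{|j|\leq n}\big|\log|h_j|\big|\Big)\qquad\text{for all }g\in U_n .
\end{equation}
For $v\in\Lambda$ we have $|g|_v\leq1$, since $g$ is regular at the generic point of $\X_v$. So \eqref{word} and Proposition \ref{birkhoff} give $\h(U_n)\ll n\rho(n)$.

By \eqref{word} and \eqref{four}, the poles of the elements of $U_n$ have order $O(n)$. Let $\ell_{i,j}$ be the $i$-th coordinate of $\tau^j$. Then $U_n\subset H^0(X,\Delta)$, where
$$\Delta=Cn\sum_{i=1}^m\sum_{|j|\leq n}(2\ell_{i,j})^*(O)$$
for a suitable integer $C$. The associated form $Q$ is positive definite. The coefficient of $a_r$ in $\ell_{i,j}$ is $O(n^{m-r})$, so the $r$-th diagonal entry of $Q$ is $O(n^{2+2(m-r)})$. Hadamard's inequality gives $\det Q\ll n^{m^2+m}$. By Proposition \ref{dim}(1), $\dim U_n\ll n^{m^2+m+1}\rho(n)$, which proves the upper bound.

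\medskip
{\em The lower bound in \eqref{claim}.}
Let $U$ be the $k$-span of the functions $t^ig$ with $0\leq i\leq n$ and $g\in\mathcal P_n$. Proposition \ref{rank} gives $\dim_kU\gg n^{m^2+m+1}$. A monomial of $\mathcal P_n$ can be written in $R$ as $g_0zg_1z\cdots zg_nz^{-n}$, where the $g_j$ are monomials in the $x_i$ and $w_i$ whose degrees add up to at most $n$. Hence $U\subset V^{4n}$.

The poles of the elements of $U$ on $X$ lie on the divisors $\ell_{i,j}^*(O)$. The functions $t$, $\sigma^j(x_i)$ and $\sigma^j(w_i)$ have absolute value at most $1$ above $\Lambda$. By \eqref{equiv}, they are uniformly bounded above $S$. Therefore $\h(U)\ll n$.

Let $e_0=\lfloor\h(U)/\h(h_n)\rfloor+1$. By Proposition \ref{birkhoff}, $e_0\ll n/\rho(n)$. Since $\h(h_n^{e_0})=e_0\h(h_n)>\h(U)$, Proposition \ref{dim}(2) shows that the sum
$$W=\sum_{0\leq i\leq n/e_0}\ \sum_{0\leq e\leq n}U\,h_n^{ie_0}\,y^e$$
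is direct. For $0\leq e\leq n$ we have $h_n^e=z^ny^ez^{-n}y^{-e}\in V^{4n}$. Thus $W\subset V^{9n}\cap A\subset M_{9n}$, and
$$\dim M_{9n}\geq\frac n{e_0}\cdot n\cdot\dim U\gg n^{m^2+m+2}\rho(n).$$
This proves \eqref{claim} and the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mathbf A_r$ be the $r$-th Weyl algebra, with $r\geq0$. The algebras
$$R_3\otimes_k\mathbf A_r\qquad\text{and}\qquad R_3\otimes_kR_2\otimes_k\mathbf A_r$$
are finitely presented. They are simple, being tensor products of simple algebras with center $k$. The tensor product of the rings $A$ for $m=2$ and $m=3$ is again an increasing union of coordinate rings of affine open subsets of an integral variety, hence a Noetherian domain. As in the previous proof, both algebras are therefore Noetherian domains. Growth functions multiply under tensor products, so their dimensions are $41/2+2r$ and $67/2+2r$. This proves (1).

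For (2), take the Rees algebra $\bigoplus_{n\geq0}V^ns^n\subset R_3[s]$. It is a connected graded domain generated by $Vs$, and its component of degree $n$ has dimension $\asymp n^{41/2}$. Its Gelfand--Kirillov dimension is $43/2$.
\end{proof}

\end{document}
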